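\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exem}[theo]{Example}
\newcommand{\p}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbb G}

\title{A Barth theorem for subvarieties of homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a smooth subvariety of a complex flag variety $Y=G/P$, and let $m$ be the largest dimension of a closed subvariety of $Y$ disjoint from $X$. We prove that all the rational cohomology of $X$ in degree greater than $\dim X+m$ comes from $Y$. For projective space this is equivalent to Barth's theorem. If $X$ meets every subvariety of complementary dimension, the range is the same as in projective space, whatever $G$ and $P$ are. The main step is to show that each Schubert class occurring in the class of $X$ annihilates the cokernel of the restriction map.
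\end{abstract}

\section*{Introduction}

Let $X\subset\p^N$ be a smooth complex variety of dimension $n$. Barth's theorem \cite{barth} says that the restriction $H^i(\p^N,\Q)\to H^i(X,\Q)$ is bijective for $i\le 2n-N$. By Poincar\'e duality, it is equivalent to say that
\begin{equation}\label{barth}
H^j(\p^N,\Q)\to H^j(X,\Q)\quad\text{is surjective for }j\ge N.
\end{equation}
Together with Zak's results on tangencies and dual varieties, it is a basic tool for studying varieties of small codimension.

One would like to have such tools in every homogeneous space $Y=G/P$. This was Chaput's reason for defining dual varieties there \cite{chaput}. Faltings \cite{faltings} and Sommese \cite{sommese} proved general connectivity theorems, but their range is much smaller than $\dim Y$. For a smooth subvariety of codimension $c$ in the Grassmannian $\G(r,V)$, Sommese obtains Barth's isomorphisms for $i\le\dim V-1-2c$. In $\G(r,\C^{2r})$, which has dimension $r^2$, this says nothing once $c\ge r$.

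Following a remark of Fulton and Lazarsfeld \cite{FL}, Debarre \cite{debarre} showed that better connectedness results hold under conditions on the cohomology class of $X$. He called $X$ \emph{cumbersome} if it meets every subvariety of complementary dimension, and conjectured a Barth type theorem for such subvarieties. Arrondo and Caravantes \cite{AC}, then Perrin \cite{perrin}, proved results of this kind for the Picard group in several homogeneous spaces. Laterveer \cite{laterveer} obtained further partial results from the bigness of the class of $X$.

\medskip
We prove that (\ref{barth}) extends to all flag varieties and all smooth subvarieties. Let $m(X)$ be the largest dimension of a closed subvariety of $Y$ which does not meet $X$. This number can be read off from the class of $X$.

\medskip\noindent
{\bf Theorem.} {\it Let $X\subset Y=G/P$ be smooth, of dimension $n$ and codimension $c$. Then $H^j(Y,\Q)\to H^j(X,\Q)$ is surjective for $j>n+m(X)$. In particular, if $X$ is cumbersome, it is surjective for $j\ge\dim Y$, and the Gysin map $H^i(X,\Q)\to H^{i+2c}(Y,\Q)$ is injective for $i\le 2n-\dim Y$.}

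\medskip
So throughout Barth's range $i\le 2n-\dim Y$, a cumbersome subvariety has no odd cohomology, its even cohomology is of type $(p,p)$, and its Betti numbers are bounded by those of $Y$. No assumption is made on the normal bundle.

Hartshorne \cite{hartshorne} gave a short proof of (\ref{barth}). By the self-intersection formula, the class $[X]$ annihilates the cokernel of the restriction map. In $\p^N$ this class is a multiple of a power of an ample class, and the hard Lefschetz theorem concludes. In $G/P$, the class $[X]$ is only a positive combination of Schubert classes, and such a combination need not satisfy hard Lefschetz. For example, the diagonal of $\p^a\times\p^a$ is cumbersome, yet its class kills the difference of the two hyperplane classes.

What we show (theorem \ref{annihilation}) is that \emph{each} Schubert class occurring in $[X]$ annihilates the cokernel separately. As in the work of Barth and Sommese, we move $X$ by the group, so that a class on $X$ extends to a general translate of $X$ (section \ref{translates}). We then degenerate this translate to a union of Schubert varieties. The extension survives up to error terms. These involve only classes of $X$ of smaller degree, so that an induction is possible (section \ref{reduction}). The idea of examining the self-intersection formula one Schubert variety at a time is due, for divisor classes, to Arrondo and Caravantes, who use the Hodge index theorem.

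\medskip
Our result has a limitation. Outside projective space the two forms of Barth's theorem are no longer equivalent, and we do not prove that restriction is bijective in low degrees. This is in fact false for $i=2n-\dim Y$ (example \ref{quadric}), so only the form (\ref{barth}) can hold without exception. Section \ref{examples} gives consequences and examples. It also shows that Zak's inequality for dual varieties does not extend to Grassmannians, which answers a question of Manivel recorded in \cite{chaput}.

\medskip\noindent
{\bf Further questions:}
\begin{itemize}
\item For cumbersome $X$, is restriction bijective in all degrees $i<2n-\dim Y$? Corollary \ref{consequences} reduces its surjectivity to a question about Schubert classes restricted to $X$.
\item Does theorem \ref{annihilation} hold for Chow groups with rational coefficients?
\item What remains true with integer coefficients? Our proof relies on Hodge theory.
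\end{itemize}

\section{The annihilation theorem}

\subsection{Notations and definition}

Cohomology has rational coefficients. Subvarieties are closed and irreducible. A \emph{manifold} is a smooth connected complex projective variety.

Let $G$ be a connected semi-simple group, and let $T\subset B\subset P$ be a maximal torus, a Borel subgroup and a parabolic subgroup. Let $B^-$ be the opposite Borel subgroup and $Y=G/P$. For a $T$-fixed point $w\in Y$, let $C_w=B.w$ and $C^w=B^-.w$, with closures $Y_w$ and $Y^w$. These have complementary dimensions, and the classes $[Y_w]$ and $[Y^w]$ form dual bases of $H^*(Y)$. The class of any subvariety is a non-negative combination of the elements of either basis; see \cite{brion}.

If $X,X'\subset Y$ are subvarieties and $g\in G$ is general, then $X\cap gX'$ is empty, or of the expected dimension and generically transverse \cite{kleiman}. Hence $[X]\cdot[X']$ is an effective class, which vanishes if and only if $X$ misses a general translate of $X'$.

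\begin{defi}
Let $X\subset Y$ be a subvariety of codimension $c\ge1$.
\begin{itemize}
\item $I_X\subset H^*(Y)$ is the span of the $[Y_w]$ such that $[X]\cdot[Y^w]\ne0$.
\item $m(X)$ is the largest dimension of a subvariety of $Y$ disjoint from $X$.
\item $X$ is \emph{cumbersome} if $m(X)$ takes its least possible value $c-1$.
\end{itemize}
\end{defi}

The space $I_X$ contains every Schubert class occurring in $[X]$. By the preceding remarks,
$$m(X)=\max\{\dim Y^w:\ [X]\cdot[Y^w]=0\}.$$
In particular,
\begin{equation}\label{ideal}
H^{2k}(Y)\subset I_X\quad\text{for all }k>m(X).
\end{equation}

\subsection{Statement}

We prove the following result for inverse images as well, since this requires no additional work. The main case is $M=Y$ and $N=X$.

\begin{theo}[Annihilation theorem]\label{annihilation}
Let $X\subset Y$ be a subvariety and let $f:M\to Y$ be a morphism from a manifold. Let $N\subset M$ be a smooth subvariety containing the set $f^{-1}(X)$. Then for all $\sigma\in I_X$ and all $a\in H^*(N)$, the class $a\cdot(f^*\sigma)_{|N}$ is the restriction of a class on $M$.
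\end{theo}

The proof is given in subsection \ref{proof}.

\section{Cohomology of general translates}\label{translates}

\subsection{Invariant classes}

Let $u:S\to Y$ and $v:S'\to Y$ be morphisms from manifolds. For $g\in G$ set
$$S\times_gS'=\{(s,s'):\ u(s)=g.v(s')\},$$
with projections $p$ to $S$ and $q$ to $S'$. These are the fibres over $G$ of a variety $\mathcal F\subset G\times S\times S'$.

The morphism $\mathcal F\to S\times S'$ is a pull-back of $G\times Y\to Y\times Y$, $(g,y)\mapsto(g.y,y)$. It is therefore a Zariski locally trivial fibration with fibre $P$, and $\mathcal F$ is smooth. Over any small enough dense Zariski open subset $G^\circ\subset G$, the maps $u$ and $g.v$ are transverse and the $S\times_gS'$ form a smooth projective family. The fibres may be empty or disconnected.

\begin{lemm}\label{invariants}
Let $g\in G^\circ$.
\begin{enumerate}
\item For $b\in H^*(S')$ we have $p_*q^*b=u^*v_*b$.
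\item The representation of $\pi_1(G^\circ)$ on $H^k(S\times_gS')$ is semi-simple.
\item Its invariants are the restrictions of the classes in $H^k(S\times S')$.
\end{enumerate}
\end{lemm}

\begin{proof}
The first point is the base change formula for transverse maps, as $g.v$ is homotopic to $v$. The second is Deligne's semi-simplicity theorem for smooth projective families \cite[4.2.6]{hodge2}.

For the third, recall that if $E$ is a smooth variety, then $H^k(E)$ has weights at least $k$. Let $H^k_{\rm pur}(E)$ denote its subspace of weight $k$. By the theorem of the fixed part \cite[4.1.1]{hodge2}, an invariant class extends to a smooth compactification of $\mathcal F$, so it comes from $H^k_{\rm pur}(\mathcal F)$. Hence it is enough to prove the following claim:

\smallskip\noindent
\emph{If $E$ is smooth and $\mathcal E\to E$ is a Zariski locally trivial fibration with fibre $P$, then $H^k_{\rm pur}(E)\to H^k_{\rm pur}(\mathcal E)$ is surjective.}
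\smallskip

The cohomology of the connected linear group $P$ is an exterior algebra on classes of degrees $2d-1$ and weights $2d$ \cite[9.1.5]{hodge3}. Thus $H^k_{\rm pur}(P)=0$ for $k>0$, and the K\"unneth formula proves the claim for a trivial fibration.

Next, let $D\subset E$ be smooth and closed, of codimension $d$. Taking the weight $k$ part of the Gysin sequence gives an exact sequence
$$H^{k-2d}_{\rm pur}(D)\to H^k_{\rm pur}(E)\to H^k_{\rm pur}(E\setminus D)\to0,$$
compatible with the corresponding sequence for $\mathcal E$. So the claim for $D$ and for $E\setminus D$ implies the claim for $E$. We conclude by induction on the number of strata in a smooth stratification of $E$ which trivialises the fibration.
\end{proof}

We write $H^{\le k}=\bigoplus_{l\le k}H^l$. The bound on the degree in the next statement is what makes our induction work.

\begin{coro}\label{push}
Let $g\in G^\circ$, $e\in H^k(S\times_gS')$ and $b\in H^*(S')$. Then
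$$p_*(e\cdot q^*b)\ \in\ H^{\le k}(S)\cdot u^*v_*H^*(S').$$
\end{coro}

\begin{proof}
As $g$ varies, $e\mapsto p_*(e\cdot q^*b)$ is a morphism from a semi-simple local system to a constant one. It kills all non-trivial simple summands, so we may assume that $e$ is invariant. By lemma \ref{invariants}, we can then write $e=\sum_\nu p^*a_\nu\cdot q^*b_\nu$ with $a_\nu\in H^{\le k}(S)$, and
$$p_*(e\cdot q^*b)=\sum_\nu a_\nu\cdot u^*v_*(b_\nu\cdot b).\qedhere$$
\end{proof}

\subsection{Extending a class to a translate}

We use the notations of theorem \ref{annihilation}. Let $\pi:\widetilde X\to X$ be a resolution of singularities. We regard $\widetilde X$, $M$ and $N$ as varieties over $Y$.

\begin{prop}\label{extension}
For any $a\in H^k(N)$ there exists $\widetilde a\in H^k(M\times\widetilde X)$ such that, for general $g\in G$, the classes $a$ and $\widetilde a$ have the same pull-back to $N\times_g\widetilde X$.
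\end{prop}

\begin{proof}
Choose $G^\circ$ so that lemma \ref{invariants} applies to both pairs $(M,\widetilde X)$ and $(N,\widetilde X)$. Let $\Omega\subset M$ be an open tubular neighbourhood of $N$ for the classical topology. The class $a$ extends to $\Omega$.

The compact set $f(M\setminus\Omega)$ is disjoint from $X$, hence from $gX$ when $g$ is close to the identity. Fix such a $g$ in $G^\circ$. The projection $M\times_g\widetilde X\to M$ then has its image in $\Omega$. So the pull-back of $a$ lies in the image of
$$H^k(M\times_g\widetilde X)\to H^k(N\times_g\widetilde X).$$
This is a morphism of semi-simple representations of $\pi_1(G^\circ)$, and the pull-back of $a$ is invariant. It is therefore the image of an invariant class, which by lemma \ref{invariants} comes from some $\widetilde a\in H^k(M\times\widetilde X)$.

The difference $a-\widetilde a$ defines a section over $G^\circ$ of the local system $H^k(N\times_g\widetilde X)$. This section vanishes at one point, so it vanishes everywhere.
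\end{proof}

\section{Reduction to Schubert varieties}\label{reduction}

\subsection{Degenerating the subvariety}

It is classical that a subvariety of $Y$ degenerates to a union of Schubert varieties; compare \cite[section 3.1]{brion}. We need the following form of this fact.

Choose a one-parameter subgroup $\lambda:\C^*\to T$ on which all positive roots are negative, and a general element $g_0\in G$. Consider the rational map
$$\p^1\times\widetilde X\dashrightarrow Y,\qquad(t,x)\mapsto\lambda(t)g_0.\pi(x).$$
There is a manifold $Z$ with a birational morphism $(\tau,\rho):Z\to\p^1\times\widetilde X$, which is an isomorphism over $\C^*\times\widetilde X$, such that this map becomes a morphism $\varphi:Z\to Y$ and the irreducible components $Z_1,\dots,Z_s$ of $\tau^{-1}(0)$ are smooth. Let $\iota_j:Z_j\to Z$ be the inclusions, and set
$$J=\sum_j\varphi_*\iota_{j*}H^*(Z_j)\ \subset H^*(Y).$$

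\begin{lemm}\label{limit}
We have $I_X\subset J$.
\end{lemm}

\begin{proof}
Let $w$ satisfy $[X]\cdot[Y^w]\ne0$. The point $w$ has a $T$-stable open neighbourhood equivariantly isomorphic to $C_w\times C^w$, in which the two cells are $C_w\times\{w\}$ and $\{w\}\times C^w$. When $t\to0$, $\lambda(t)$ contracts $C^w$ to $w$, and $\lambda(t)^{-1}$ contracts $C_w$ to $w$.

Since $g_0$ is general, $g_0X$ meets $C^w$ transversely at some smooth point. At this point the projection of $g_0X$ to $C_w$ is a submersion. So there is a holomorphic map $\psi$, from a neighbourhood of $w$ in $C_w$ to $C^w$, whose graph lies in $g_0X$.

Let $y\in C_w$. For small $t$, the point
$$\bigl(y,\ \lambda(t).\psi(\lambda(t)^{-1}.y)\bigr)$$
is defined and belongs to $\lambda(t)g_0X$. It tends to $(y,w)$ when $t\to0$. Since $Z$ is compact, it follows that $Y_w\subset\varphi(\tau^{-1}(0))$. Thus some subvariety of some $Z_j$ maps generically finitely onto $Y_w$, and $[Y_w]\in J$.
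\end{proof}

\subsection{Classes vanishing on the general fibre}

The next lemma is part of the Clemens--Schmid exact sequence \cite{clemens}. We include a proof, since our special fibre may be non-reduced.

\begin{lemm}\label{vertical}
Let $F$ be a disjoint union of manifolds of dimension $d$, with a morphism $\theta:F\to\p^1$. Assume that the set $F_0=\theta^{-1}(0)$ is a union of smooth divisors $\kappa_j:F_j\to F$. Let $e\in H^k(F)$ vanish on all but finitely many fibres. Then there are classes $e_j\in H^{k-2}(F_j)$ such that $e-\sum_j\kappa_{j*}e_j$ vanishes on $F_0$.
\end{lemm}

\begin{proof}
By the decomposition theorem \cite[6.2.5]{BBD}, we have $R\theta_*\Q\simeq\mathcal A\oplus\mathcal B$, where $\mathcal B$ has finite support and $\mathcal A$ is a sum of shifts of sheaves, each the ordinary direct image of a local system on a dense open subset of $\p^1$. The latter sheaves have no non-zero section with finite support. So the section of $R^k\theta_*\Q$ defined by $e$ is a section of $\mathcal H^k(\mathcal B)$. Therefore $e_{|F_0}$ lies in the image of
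$$H^k(F,F\setminus F_0)\to H^k(F_0).$$

This is a morphism of mixed Hodge structures, and its target has weights at most $k$. The source is dual to $H^{2d-k}(F_0)(d)$. So it has weights at least $k$, and its part of weight $k$ is the image of $\bigoplus_jH^{k-2}(F_j)(-1)$ \cite[8.2.4 and 8.2.5]{hodge3}. By strictness, $e_{|F_0}$ is the image of an element of weight $k$, which proves the lemma.
\end{proof}

\subsection{Proof of the annihilation theorem}\label{proof}

Let $u=f_{|N}$ and let $R\subset H^*(N)$ be the image of $H^*(M)$. It is a subring containing $u^*H^*(Y)$. By lemma \ref{limit}, it is enough to show that
\begin{equation}\label{induction}
H^k(N)\cdot u^*J\subset R
\end{equation}
for all $k$. We argue by induction on $k$, the statement being empty for $k<0$.

Let $a\in H^k(N)$. Take $\widetilde a$ as in proposition \ref{extension}, and write $\widetilde a=\sum_\nu \mu_\nu\otimes x_\nu$ with $\mu_\nu\in H^*(M)$ and $x_\nu\in H^*(\widetilde X)$. Let $r_\nu\in R$ be the restriction of $\mu_\nu$.

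Fix a general $g\in G$. Regarding $Z$ as a variety over $Y$ through $\varphi$, set
$$F=N\times_gZ,\qquad F_j=N\times_gZ_j,$$
with projections $p,q$ and $p_j,q_j$. By transversality, $F$ is smooth and $F_j=q^{-1}(Z_j)$ is a smooth divisor in it, possibly empty. Let $\kappa_j$ be its inclusion. Consider the class
$$e=p^*a-\sum_\nu p^*r_\nu\cdot q^*\rho^*x_\nu\ \in H^k(F).$$
The fibre of $\tau\circ q$ over $t\in\C^*$ is $N\times_{g\lambda(t)g_0}\widetilde X$. Since $g$ is general, proposition \ref{extension} applies to $g\lambda(t)g_0$ for all but finitely many $t$, and $e$ vanishes on these fibres. Lemma \ref{vertical} gives classes $e_j\in H^{k-2}(F_j)$ such that $e-\sum_j\kappa_{j*}e_j$ vanishes on every $F_l$.

Now let $b\in H^*(Z_l)$ for some $l$, and let $\beta=\iota_{l*}b\in H^*(Z)$. We have $q^*\beta=\kappa_{l*}q_l^*b$, so $q^*\beta$ annihilates any class which vanishes on $F_l$. Hence
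$$e\cdot q^*\beta=\sum_j\kappa_{j*}\bigl(e_j\cdot q_j^*\iota_j^*\beta\bigr).$$
We push this equality forward to $N$. By the first point of lemma \ref{invariants}, we get
$$a\cdot u^*\varphi_*\beta\ =\ \sum_\nu r_\nu\cdot u^*\varphi_*(\rho^*x_\nu\cdot\beta)\ +\ \sum_jp_{j*}\bigl(e_j\cdot q_j^*\iota_j^*\beta\bigr).$$
The first sum belongs to $R$. By corollary \ref{push}, applied to the pairs $(N,Z_j)$, the second sum belongs to $H^{\le k-2}(N)\cdot u^*J$. This is contained in $R$ by induction.

The classes $\varphi_*\beta$ span $J$, so (\ref{induction}) holds and theorem \ref{annihilation} is proved.\qed

\section{Consequences and examples}\label{examples}

\subsection{Barth's theorem}

\begin{theo}\label{main}
In the situation of theorem \ref{annihilation}, assume that $f_{|N}$ is finite, and let $n=\dim N$. Then the restriction $H^j(M)\to H^j(N)$ is surjective for $j>n+m(X)$, and the Gysin map $H^i(N)\to H^*(M)$ is injective for $i<n-m(X)$.
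\end{theo}

\begin{proof}
Let $h$ be an ample class on $Y$. Its pull-back to $N$ is ample. Let $j=n+k$ with $k>m(X)$. By the hard Lefschetz theorem, $H^j(N)=H^{n-k}(N)\cdot(f^*h^k)_{|N}$. By (\ref{ideal}), $h^k\in I_X$. So the first assertion follows from theorem \ref{annihilation}. The second is its Poincar\'e dual.
\end{proof}

Taking $M=Y$ and $N=X$ gives the theorem of the introduction. Indeed, if $X$ is cumbersome, then $n+m(X)=\dim Y-1$.

\begin{coro}\label{consequences}
Let $X\subset Y$ be smooth of dimension $n$ and codimension $c$, and let $i<n-m(X)$. For cumbersome $X$, this means $i\le2n-\dim Y$.
\begin{enumerate}
\item $H^{p,q}(X)=0$ if $p+q=i$ and $p\ne q$. Moreover $b_i(X)\le b_{i+2c}(Y)$.
\item $H^{2n-i}(X)$ is spanned by the classes of the intersections of $X$ with general translates of Schubert varieties. In particular, the Hodge conjecture holds in this degree.
\item In any family of smooth subvarieties of $Y$ containing $X$, the monodromy acts trivially on $H^i(X)$.
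\item The restriction $H^i(Y)\to H^i(X)$ is surjective if and only if every $\sigma\in H^{2n-i}(Y)$ with $\sigma\cdot[X]=0$ restricts to zero on $X$.
\end{enumerate}
\end{coro}

\begin{proof}
The Gysin map embeds $H^i(X)$ in $H^{i+2c}(Y)(c)$, compatibly with Hodge structures and with monodromy. This gives the first and third points. The second is the surjectivity of restriction in degree $2n-i$. For the last, restriction is surjective in degree $i$ if and only if the Gysin map is injective in degree $2n-i$. Every class of this degree is some $\sigma_{|X}$, whose Gysin image is $\sigma\cdot[X]$.
\end{proof}

In a Grassmannian, write $[X]=\sum a_\lambda\sigma_\lambda$, where $\lambda$ runs over the partitions in the relevant rectangle. Then $m(X)$ is the largest size of a partition in this rectangle which contains no $\lambda$ with $a_\lambda\ne0$.

\subsection{Sharpness}

\begin{exem}
The bound cannot be improved for cumbersome subvarieties, in any codimension. For the Segre variety $X=\p^1\times\p^{n-1}\subset\p^{2n-1}$, the group $H^{2n-2}(X)$ has rank two. So restriction is not surjective in degree $\dim Y-1$.
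\end{exem}

\begin{exem}
The dependence on $m(X)$ is also optimal. Let $Y=\p^a\times Y'$ with $a\ge2$ and $Y'$ any flag variety. Let $X=D\times Y'$, where $D$ is a smooth hypersurface of degree at least three. A subvariety disjoint from $X$ projects to a point of $\p^a$, so $m(X)=\dim Y'$. The product of a non-zero primitive class in $H^{a-1}(D)$ with the class of a point of $Y'$ does not come from $Y$. Its degree is exactly $\dim X+m(X)$.
\end{exem}

\begin{exem}\label{quadric}
The following classical example shows that Barth's theorem in its low degree form fails in $G/P$. Let $k\ge2$. The tensor product of two symplectic forms defines a smooth quadric $Y\subset\p(\C^2\otimes\C^{2k})$ of dimension $4k-2$, which contains $X=\p^1\times\p^{2k-1}$. Here $c=2k-2$ and $H^{2c}(Y)$ has rank one, so $X$ is cumbersome. We have $2\dim X-\dim Y=2$, but $b_2(X)=2$ and $b_2(Y)=1$. By theorem \ref{main}, the Gysin map embeds $H^2(X)$ in the middle cohomology of $Y$, which does have rank two.
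\end{exem}

\subsection{Dual varieties}

Dual varieties are defined in \cite{chaput} by means of the natural map $t_P:T^*Y\to\mathfrak g^*$, restricted to the conormal bundle of $X$. The number $m(X)$ bounds the contact loci of this map as well, in analogy with Zak's theorem on tangencies.

\begin{prop}
Let $X\subset Y$ be smooth and let $\xi\in\mathfrak g^*$ be non-zero. The set of points of $X$ at which $\xi$ is a conormal vector has dimension at most $m(X)$.
\end{prop}

\begin{proof}
Let $L$ be a component of this set. Along $L$, the conormal bundle has the nowhere vanishing section $\xi$, so its top Chern class vanishes on $L$. By the self-intersection formula, $[X]\cdot[L]=0$. A general translate of $L$ is therefore disjoint from $X$.
\end{proof}

In projective space, Zak's theorem also gives $\dim X^*\ge\dim X$ for smooth non-linear $X$. Manivel asked whether the dual variety $X^Q$ of \cite{chaput} satisfies the same inequality. It does not, even for ample divisors, and the gap is unbounded.

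Recall the definition for $X\subset\G(r,V)$, with $2r<\dim V$. A conormal vector at $L\in X$ is a linear map $V/L\to L$. The variety $X$ is \emph{suitable} if some conormal vector has rank $r$. Then $X^Q$ is the closure of the set of kernels of these vectors, viewed as subspaces of $V$. For $r=2$, the next statement follows from \cite[proposition 4.2]{chaput}.

\begin{prop}
Let $r\ge2$ and $\dim V=2r+1$. A general hyperplane section $X$ of $\G(r,V)$ is smooth and suitable, and $\dim X^Q\le\dim X-r$.
\end{prop}

\begin{proof}
Write $X=\{L:\omega_{|L}=0\}$ with $\omega\in\wedge^rV^*$ general. The conormal line at $L$ is spanned by
$$V/L\to\wedge^{r-1}L^*\simeq L,\qquad v\mapsto\omega(v,\cdot)_{|L}.$$
For fixed $L$, every linear map arises in this way from some $\omega$. Since the variety of pairs $(\omega,L)$ with $\omega_{|L}=0$ is irreducible, the map has rank $r$ for a general pair. So $X$ is suitable.

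When the rank is $r$, the kernel is $K/L$ with $\dim K=r+1$, and $\omega_{|K}=0$. Thus $X^Q$ lies in the zero locus of a general section of the globally generated bundle $\wedge^rK^*$ on $\G(r+1,V)$. This bundle has rank $r+1$, and $\dim\G(r+1,V)=\dim X+1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} E. Arrondo, J. Caravantes, \emph{On the Picard group of low-codimension subvarieties}, Indiana Univ. Math. J. 58 (2009), 1023--1050.

\bibitem{barth} W. Barth, \emph{Transplanting cohomology classes in complex-projective space}, Amer. J. Math. 92 (1970), 951--967.

\bibitem{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem{brion} M. Brion, \emph{Lectures on the geometry of flag varieties}, in Topics in cohomological studies of algebraic varieties, Birkh\"auser (2005), 33--85.

\bibitem{chaput} P.-E. Chaput, \emph{Dual varieties of subvarieties of homogeneous spaces}, arXiv:math/0702829.

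\bibitem{clemens} C. H. Clemens, \emph{Degeneration of K\"ahler manifolds}, Duke Math. J. 44 (1977), 215--290.

\bibitem{debarre} O. Debarre, \emph{Th\'eor\`emes de connexit\'e pour les produits d'espaces projectifs et les grassmanniennes}, Amer. J. Math. 118 (1996), 1347--1367.

\bibitem{hodge2} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971), 5--57.

\bibitem{hodge3} P. Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES 44 (1974), 5--77.

\bibitem{faltings} G. Faltings, \emph{Formale Geometrie und homogene R\"aume}, Invent. Math. 64 (1981), 123--165.

\bibitem{FL} W. Fulton, R. Lazarsfeld, \emph{Connectivity and its applications in algebraic geometry}, Lecture Notes in Math. 862 (1981), 26--92.

\bibitem{hartshorne} R. Hartshorne, \emph{Varieties of small codimension in projective space}, Bull. Amer. Math. Soc. 80 (1974), 1017--1032.

\bibitem{kleiman} S. Kleiman, \emph{The transversality of a general translate}, Compositio Math. 28 (1974), 287--297.

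\bibitem{laterveer} R. Laterveer, \emph{A note about connectedness theorems \`a la Barth}, arXiv:1609.08797.

\bibitem{perrin} N. Perrin, \emph{Small codimension subvarieties in homogeneous spaces}, Indag. Math. 20 (2009), 557--581.

\bibitem{sommese} A. J. Sommese, \emph{Complex subspaces of homogeneous complex manifolds II: homotopy results}, Nagoya Math. J. 86 (1982), 101--129.

\end{thebibliography}

\end{document}
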